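\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{1em}{}
\renewcommand{\thesubsubsection}{(\thesubsection.\arabic{subsubsection})}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newcommand{\IZ}{\mathbb Z}\newcommand{\IQ}{\mathbb Q}\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}\newcommand{\IP}{\mathbb P}\newcommand{\IF}{\mathbb F}
\newcommand{\sO}{\mathcal O}\newcommand{\sX}{\mathcal X}\newcommand{\sC}{\mathcal C}
\newcommand{\sH}{\mathcal H}\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\renewcommand{\H}{\mathrm H}\newcommand{\HKn}{\mathrm{K3}^{[n]}}
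\newcommand{\NS}{\mathrm{NS}}\newcommand{\Pic}{\mathrm{Pic}}\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Amp}{\mathrm{Amp}}\newcommand{\Nef}{\mathrm{Nef}}\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Def}{\mathrm{Def}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}\newcommand{\cris}{\mathrm{cris}}

\title{\large\textbf{On the Cone and SYZ Conjectures for Irreducible Symplectic Varieties in Positive Characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the ample cone of a variety of hyperk\"ahler type in positive characteristic, for every deformation type with $b_2\ge5$ and every height. Its walls are dual to rational curves that lift to characteristic zero. We deduce the Morrison--Kawamata cone conjecture for all $\HKn$-type varieties in characteristic $p>n+1$, and for non-supersingular varieties of any type. We also show that the SYZ conjecture passes from characteristic zero to characteristic $p$. As an application, we answer a question of F.~Charles on big and nef line bundles for $\HKn$-type varieties in each characteristic $p>n+1$.
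\end{abstract}

\tableofcontents

\section{Introduction}

Much of the geometry of a complex \emph{irreducible symplectic}, or \emph{hyperk\"ahler}, variety can be read from its second cohomology lattice. The Torelli theorem recovers the variety. A distinguished set of negative classes cuts out the ample cone, on which the automorphism group acts with a polyhedral fundamental domain. The isotropic rays on the boundary of this cone correspond, according to the SYZ conjecture, to Lagrangian fibrations.

In characteristic $p$, Yang \cite{Yang} constructed moduli spaces of $\HKn$-type varieties and proved a Torelli theorem for the supersingular ones. That theorem takes the ample cone as part of its input. Our goal is to describe this cone, its automorphisms and its isotropic rays. We work with the following class of varieties, which is modeled on the excellent reductions of \cite{Yang} and \cite{FHL}. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $W=W(k)$.

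\begin{defn}\label{def}
A smooth projective variety $X$ of dimension $2n$ over $k$ is \emph{of hyperk\"ahler type} if the following conditions hold.
\begin{enumerate}[label=\upshape(\alph*)]
\item $X$ has a smooth projective lift over a finite extension of $W$, whose geometric generic fiber is irreducible symplectic, has $b_2\ge5$, and has the same Hodge numbers as $X$.
\item $\H^0(\Omega^2_X)$ is spanned by a nowhere degenerate form, and the pairing $\H^1(T_X)\times\H^1(\Omega^1_X)\to\H^2(\sO_X)$ is perfect.
\item The deformation space $\Def(X)$ is formally smooth over $W$.
\end{enumerate}
We call $X$ \emph{supersingular} if its formal Brauer group has infinite height.
\end{defn}

Condition (c) is clear when $h^{1,2}=0$, and in general it follows from (a) and (b) by \cite{BT}. Every $\HKn$-type variety in the sense of \cite{Yang} is of hyperk\"ahler type when $p>n+1$ \cite[\S2]{Yang}. By spreading out, every complex deformation type with $b_2\ge5$ gives examples in all but finitely many characteristics.

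The group $\NS(X)$ carries a Beauville--Bogomolov form $q$, with positive cone $\Pos(X)$ (see \S2.1). For a polarization $H$, let $\Delta_H\subset\NS(X)$ be the set of specializations of primitive MBM classes on lifts of $(X,H)$ to characteristic zero. MBM classes are recalled below. Our main result says that every wall of the ample cone comes from characteristic zero.

\begin{thm}\label{ample}
Let $X$ be of hyperk\"ahler type and let $H$ be a polarization.
\begin{enumerate}[label=\upshape(\alph*)]
\item The form $q$ is negative and bounded on $\Delta_H$. The ample cone of $X$ is the connected component containing $H$ of
\[\Pos(X)\smallsetminus\bigcup_{\delta\in\Delta_H}\delta^\perp .\]
\item If $L\in\NS(X)_\IR$ is nef but not ample and $q(L)>0$, then there is a rational curve $C\subset X$ with $L\cdot C=0$ whose normalization map lifts to characteristic zero together with $(X,H)$. The class of $C$ is $q$-dual to a multiple of an element of $\Delta_H$.
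\end{enumerate}
\end{thm}

Let $\Nef^+(X)$ be the convex cone spanned by the nef line bundles. The next theorem is the Morrison--Kawamata cone conjecture, in Morrison's formulation.

\begin{thm}\label{cone}
Let $X$ be of hyperk\"ahler type. Assume that $X$ is not supersingular, or that $X$ is of $\HKn$-type with $n\ge2$ and $p>n+1$. Then the action of $\Aut(X)$ on $\Nef^+(X)$ has a rational polyhedral fundamental domain.
\end{thm}

In characteristic zero, the SYZ conjecture asserts that a nef line bundle $L$ with $q(L)=0$ is semiample.

\begin{thm}\label{SYZ}
Let $X$ be of hyperk\"ahler type, and suppose that the SYZ conjecture holds for the projective lifts of $(X,H)$ for some polarization $H$. Then every nontrivial nef line bundle $L$ on $X$ with $q(L)=0$ is semiample. All fibers of the associated fibration have dimension $n$.
\end{thm}

The hypothesis is a theorem for $\HKn$-type varieties (\cite{BM}, \cite{MarkmanLag}, \cite{MatIso}), so for them Theorem~\ref{SYZ} is unconditional when $p>n+1$. For general deformation types, see the recent preprint of Engel and Mauri \cite{EM}.

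Theorem~\ref{ample} is modeled on, and uses, the following result. A class $\delta\in\NS(Y)$ of negative square on a complex irreducible symplectic variety $Y$ is called \emph{MBM} if a very general deformation of the pair $(Y,\delta)$ contains a rational curve.

\begin{thm}[Amerik--Verbitsky \cite{AV1,AV2,AV3}]\label{AV}
Assume $b_2(Y)\ge5$. The ample cone of $Y$ is a connected component of the complement in $\Pos(Y)$ of the hyperplanes orthogonal to MBM classes. The squares of primitive MBM classes are bounded in terms of the deformation type of $Y$.
\end{thm}

Over $\IC$, the cone conjecture for these varieties is due to Markman--Yoshioka \cite{MY} and Amerik--Verbitsky. The walls for $\HKn$-type were computed in \cite{BM}, \cite{BHT} and \cite{Mongardi}. In odd characteristic, Lieblich and Maulik \cite{LM} proved the cone conjecture for K3 surfaces. In that case the walls come from $(-2)$-curves, and Riemann--Roch and adjunction suffice to find them. We know of no earlier analogue of Theorems~\ref{ample} and~\ref{cone} in higher dimensions.

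As an application we consider a question of Charles \cite{Charles} on birational boundedness. For ample line bundles on $\HKn$-type varieties it is answered in \cite[\S5.1]{Yang}. We treat big and nef line bundles, as in the original question.

\begin{thm}\label{charles}
Fix $n\ge2$, $d\ge1$ and a prime $p>n+1$. There are integers $r,N,D$ with the following property. If $X$ is a $\HKn$-type variety in characteristic $p$ and $L$ is a nef line bundle with $L^{2n}=d$, then $|rL|$ maps $X$ birationally onto a variety of degree at most $D$ in a projective space of dimension at most $N$.
\end{thm}

Some natural questions are left open. We do not construct flops or the contractions of big and nef classes. The bounds in Theorem~\ref{charles} may depend on $p$. For supersingular varieties of other deformation types, we only reduce the cone conjecture to a finiteness statement for polarizations, given in \ref{criterion}.

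\paragraph{Sketch of Main Ideas}
Over $\IC$, an extremal rational curve moves in a family of dimension $2n-2$. Ran's dimension count \cite{Ran} then shows that it survives along a hypersurface in the deformation space. The bound $2n-2$ is proved by pulling back the symplectic form, and this argument fails in characteristic $p$. A dominant map can kill the form, and most strata of supersingular K3 surfaces are known to consist of unirational surfaces \cite{Zou}.

We replace the form by the relation $\alpha^{n+1}=0$ for isotropic classes $\alpha$, which is inherited from any lift. It forces a nef class $L$ to have large numerical dimension on every large subvariety. This gives the bound $2n-2$ for rational curves of minimal degree with $L\cdot C=0$. The idea is close to the characterization of semismall maps by the hard Lefschetz property \cite{dCM}.

Two more steps are needed. We produce the rational curves by adjunction for the Frobenius trace and bend-and-break, following the method of Cascini, Tanaka and Xu \cite{CTX}. We then show, by a computation with F-crystals in the style of Ogus \cite{Ogus}, that Ran's hypersurface does not lie in characteristic $p$. The same relation $\alpha^{n+1}=0$ proves Theorem~\ref{SYZ}. It bounds the union of all limits of Lagrangian fibers through a point, so that we can find a divisor avoiding that point.

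\paragraph{Organization of Paper}
In \S2 we discuss the Beauville--Bogomolov form and the deformation theory. In \S3 we construct rational curves, bound their deformations and lift them. Theorems~\ref{ample}, \ref{cone} and~\ref{SYZ} are proved in \S4. In \S5 we work out the case of fourfolds and prove Theorem~\ref{charles}.

\paragraph{Notations and Conventions}
\begin{itemize}
\item By descending $X$ to a smaller algebraically closed field, we may assume that $k$ is countable. This changes neither $\Pic(X)$ nor $\Aut(X)$, since both are represented by \'etale group schemes. We fix an isomorphism between $\IC$ and an algebraic closure of $W[1/p]$.
\item A \emph{lift} is a smooth projective lift over a finite extension $V$ of $W$. We use the same word for its complex fiber $Y$. Specialization identifies the $\ell$-adic cohomology rings of $X$ and $Y$.
\item Line bundles are written additively. A closed set is \emph{$L$-trivial} if $L$ has degree zero on every curve in it.
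\item In \S\S2--4, $X$ is of hyperk\"ahler type, $H$ is a polarization, and $m=h^1(T_X)=b_2-2\ge3$.
\end{itemize}

\section{General Properties of Varieties of Hyperk\"ahler Type}

\subsection{Beauville--Bogomolov Forms}
The variety $X$ is simply connected, and $\H^1(\sO_X)=\H^0(\Omega_X^1)=0$. Hence $\Pic(X)=\NS(X)$ is torsion-free. Define an integral bilinear form on it by
\[
q(\alpha,\beta)=(2n-1)(H^{2n})(\alpha\beta H^{2n-2})-(2n-2)(\alpha H^{2n-1})(\beta H^{2n-1}).
\]
By the Hodge index theorem, $q$ is nondegenerate with exactly one positive direction. Let $\Pos(X)$ be the component of $\{q>0\}\subset\NS(X)_\IR$ that contains $H$.

\begin{lemma}\label{BB}
Let $Y$ be an irreducible symplectic lift, with Beauville--Bogomolov form $q_Y$.
\begin{enumerate}[label=\upshape(\alph*)]
\item $q$ is a nonzero multiple of the restriction of $q_Y$. If $H$ extends to $Y$, the factor is positive and depends only on the deformation type of $(Y,H)$.
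\item There is $c>0$ with $\alpha^{2n}=c\,q(\alpha)^n$ for all $\alpha\in\NS(X)_\IR$. If $q(\alpha)=0$, then $\alpha^{n+1}$ is numerically trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
Polarizing the Fujiki relation $\alpha^{2n}=c_Yq_Y(\alpha)^n$ gives $q=c_Y^2q_Y(H)^{2n-1}q_Y$. This proves (a) and the first claim of (b). By the theorem of Bogomolov and Verbitsky \cite{Bog}, $\alpha^{n+1}=0$ for every isotropic $\alpha\in\H^2(Y,\IC)$. Transport this to $\H^*(X,\overline\IQ_\ell)$ by an isomorphism $\overline\IQ_\ell\cong\IC$.
\end{proof}

It follows that $\Amp(X)\subset\Pos(X)$, that $q$ depends on $H$ only through a positive factor, and that $\Aut(X)$ preserves $q$. The next lemma is our substitute for the symplectic form.

\begin{lemma}\label{degree}
Let $L\ne0$ be a nef real class and let $Z\subset X$ be a subvariety of dimension $w$. Let $j$ be the largest integer with $L^jH^{w-j}\cdot Z\neq0$. Then $j\ge2(w-n)$ if $q(L)>0$, and $j\ge w-n$ if $q(L)=0$.
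\end{lemma}
\begin{proof}
We may assume that $w>n$ and that $L$ is not proportional to $H$. The polynomial $P(t)=(H+tL)^w\cdot Z$ is nonzero of degree $j$. Let $t_0$ be a root of $q(H+tL)$, and put $\alpha=H+t_0L$. Expand $(\alpha+(t-t_0)L)^w$ and use $\alpha^{n+1}\equiv0$. This shows that $(t-t_0)^{w-n}$ divides $P$. The plane spanned by $H$ and $L$ has signature $(1,1)$. So there are two distinct roots if $q(L)>0$, and one root if $q(L)=0$.
\end{proof}

\subsection{Local Deformation Theory}

\subsubsection{}\label{family}
Since $\H^0(T_X)=0$, the stack of polarized varieties is Deligne--Mumford near $(X,H)$. Choose an \'etale neighborhood $(S,s)$ which is an affine scheme of finite type over $W$. Let $\sX\to S$ be its polarized family. The lifts of $(X,H)$ are the $V$-points of $S$ through $s$.

Deforming a line bundle imposes one equation, because $h^2(\sO_X)=1$ \cite[Prop.~1.5]{Deligne}. Thus $\widehat\sO_{S,s}$ is the quotient of $W[\![t_1,\dots,t_m]\!]$ by one element, and $\dim\sO_{S,s}\ge m$.

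The sum of the Hodge numbers of $X$ equals the sum of its Betti numbers. By semicontinuity, after shrinking $S$, every geometric fiber has the Hodge numbers of $X$ and satisfies Definition~\ref{def}(b). The fibers in characteristic $p$ then have torsion-free crystalline cohomology and degenerate Hodge--de Rham spectral sequence.

\begin{lemma}\label{lifts}
Every lift $Y$ of $X$ is irreducible symplectic. The lifts of $(X,H)$ have finitely many polarized deformation types.
\end{lemma}
\begin{proof}
The variety $Y$ is symplectic, with $h^{2,0}=1$ and $\chi(\sO_Y)=n+1\neq0$. By the decomposition theorem, its universal cover is a product of irreducible symplectic varieties. A deck transformation preserves the symplectic form, so it permutes the forms of the factors. Its holomorphic Lefschetz number is therefore positive, and it must be the identity. Now $h^{2,0}=1$ shows that there is only one factor. The second claim holds because $S_\IC$ has finitely many components.
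\end{proof}

\begin{proposition}\label{crystal}
Let $T$ be a connected smooth $k$-variety with a morphism to $S\otimes k$ whose image has dimension at least $m-1$. Then the morphisms of F-isocrystals $\H^2_\cris(\sX_T/T)\to\sO_T(-1)$ form a $\IQ_p$-vector space of dimension at most one.
\end{proposition}
\begin{proof}
Such a morphism is determined by its value at one point. We may therefore shrink $T$, and cut it down so that it is generically finite over its image. Pullback along a purely inseparable map is fully faithful on F-isocrystals. So we may assume that $T$ is unramified over $S\otimes k$, of dimension at least $m-1$. The Kodaira--Spencer map of $\sX_T$ is then injective.

Let $M=\H^{4n-2}_\cris(\sX_T/T)(2n-2)$, with Frobenius $\varphi$. The Hodge filtration on $M/pM$ has graded pieces $\gr^0,\gr^1,\gr^2$ of ranks $1,m,1$. They are Serre dual to $\H^0(\Omega^2)$, $\H^1(\Omega^1)$ and $\H^2(\sO)$. By Definition~\ref{def}(b), cup product gives isomorphisms from $\H^1$ of the relative tangent bundle to both
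\begin{equation}\label{KS}
\Hom(\gr^2,\gr^1)\quad\text{and}\quad\Hom(\gr^1,\gr^0).
\end{equation}
By Poincar\'e duality, the morphisms in question are the horizontal sections $\xi$ of $M[1/p]$ with $\varphi\xi=p\xi$. Suppose that there are two independent ones. After saturating, we find such sections $\xi_1,\xi_2$ of $M$ whose reductions $\bar\xi_1,\bar\xi_2$ are linearly independent over $\IF_p$.

Let $M'$ be the value of $M$ over an algebraic closure of $k(T)$. By Mazur's theorem \cite[Thm~8.26]{BO}, $\Fil^i(M'/pM')$ is the image of $\{x\in M':\varphi x\in p^iM'\}$. In particular $\bar\xi_1,\bar\xi_2\in\Fil^1$.

Let $E$ be their span over $k(T)$, and let $\bar E$ be its image in $\gr^1$. Since $E\subset\Fil^1$ is stable under the Gauss--Manin connection, every tangent vector of $T$ kills $\bar E$ under the second map in \eqref{KS}. Hence $\dim\bar E\le m-\dim T\le1$. If $E$ contained $\Fil^2$, the first map in \eqref{KS} would give $\dim\bar E\ge\dim T\ge2$. So $E\cap\Fil^2=0$ and $\dim E=1$.

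Write $\bar\xi_2=\lambda\bar\xi_1$, where $\lambda\notin\IF_p$. In $M'$ we have $\xi_2-[\lambda]\xi_1=pz$ for some $z$, where $[\lambda]$ is the Teichm\"uller lift. Applying $\varphi/p$ gives $\xi_2-[\lambda]^p\xi_1=\varphi z$. Since $[\lambda]-[\lambda]^p$ is a unit, subtraction shows that $\xi_1=\varphi y+pz'$ for some $y,z'\in M'$. Then
\[\varphi(\xi_1-py)=p\xi_1-p\,\varphi y=p^2z'.\]
Thus $\bar\xi_1\in\Fil^2$, a contradiction.
\end{proof}

\begin{corollary}\label{liftL}
A line bundle $L$ on $X$ which is not proportional to $H$ extends to some lift of $(X,H)$.
\end{corollary}
\begin{proof}
The relative Picard scheme of $\sX/S$ is unramified over $S$. It has an irreducible component through $[L]$ of local dimension at least $m-1$. If this component is flat over $W$, we are done. Otherwise apply \ref{crystal} to a smooth alteration of it. The functionals $\alpha\mapsto\alpha LH^{2n-2}$ and $\alpha\mapsto\alpha H^{2n-1}$ are then proportional on $\H^2_\cris(X/W)$, and hence on $\NS(X)$. By the Hodge index theorem, $L$ is proportional to $H$.
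\end{proof}

\section{Rational Curves}

\subsection{Existence}
We first find rational curves on the boundary of the nef cone. The argument uses only that $X$ is smooth with trivial canonical bundle. It is a variant of the method of \cite{CTX}.

\begin{proposition}\label{exist}
Let $L$ be a nef real class which is not ample, with $q(L)>0$. Then $X$ contains a rational curve $C$ with $L\cdot C=0$.
\end{proposition}
\begin{proof}
\textbf{Step 1: a null subvariety.} The class $L$ is big by \ref{BB}. By \cite[Thm~1.4]{Birkar}, its augmented base locus $\mathbf B_+(L)$ is the union of the positive-dimensional subvarieties on which $L$ is not big. It is nonempty because $L$ is not ample. Let $Z$ be an irreducible component of it, of dimension $v$. Then $0<v<2n$ and $L^v\cdot Z=0$.

Choose a small ample real class $A$ such that $L-A$ is rational and has stable base locus $\mathbf B_+(L)$. Choose a positive multiple $D$ of $L-A$ which is a line bundle with this base locus.

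\textbf{Step 2: adjunction.} Let $Z^\nu$ be the normalization of $Z$. We claim that
\begin{equation}\label{adj}
-K_{Z^\nu}\equiv (A_1-bL)|_{Z^\nu}+E
\end{equation}
with $A_1$ an ample real class, $b>0$, and $E$ an effective Weil $\IQ$-divisor.

Let $\fm$ be the maximal ideal of $\sO_{X,Z}$, and let $\fa$ be the base ideal of $|D|$ in this ring. Then $\fm^N\subset\fa\subset\fm$ for some $N$. Choose a line bundle $G$ such that $I_Z\otimes G$ is globally generated. For $Q=p^e$, let $r$ be the largest integer with $\fa^r\not\subset\fm^{[Q]}$. Since $\fm^{Q-1}\not\subset\fm^{[Q]}$, we have $r\ge\lfloor(Q-1)/N\rfloor$.

Some product of $r$ sections of $D$ lies outside $\fm^{[Q]}$, and $\fm^N$ multiplies it into $\fm^{[Q]}$. Multiplying it by $i<N$ suitable sections of $I_Z\otimes G$, we obtain a section
\[u\in\H^0(X,rD+iG)\quad\text{with}\quad u\in(\fm^{[Q]}:\fm)\smallsetminus\fm^{[Q]}.\]
As $K_X=0$, multiplication by $u$ followed by the Frobenius trace is a map $F^e_*\sO_X(-rD-iG)\to\sO_X$. By Fedder's lemma, it preserves $I_Z$ and induces a nonzero map on $Z$. Both assertions can be checked at the generic point of $Z$. The induced map extends to $Z^\nu$ (see \cite[1.2.E(4)]{BK}). By duality for Frobenius,
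\[(1-Q)K_{Z^\nu}+(rD+iG)|_{Z^\nu}\]
is linearly equivalent to an effective divisor. Divide by $Q-1$ and take $e$ large. Then $r/(Q-1)\ge1/(2N)$, while $i/(Q-1)$ is as small as we like. This gives \eqref{adj}.

\textbf{Step 3: bend-and-break.} The polynomial $P(t)=(L+tH)^v\cdot Z$ has nonnegative coefficients and no constant term. Hence, for $t>0$,
\[L(L+tH)^{v-1}\cdot Z\le P(t)\le tP'(t)=vt\,H(L+tH)^{v-1}\cdot Z.\]
Approximate $L+tH$ by an ample rational class. Let $\Gamma_t\subset Z^\nu$ be a general complete intersection curve cut out by a large multiple of this class. Then $\Gamma_t$ lies in the smooth locus, is not contained in the support of $E$, and satisfies $L\cdot\Gamma_t\le2vt\,H\cdot\Gamma_t$. By \eqref{adj}, there is $a>0$ with $-K_{Z^\nu}\cdot\Gamma_t\ge a\,H\cdot\Gamma_t$ for all small $t$.

Apply the Miyaoka--Mori theorem \cite[Thm~II.5.8]{Kollar} to the nef class $H+t^{-1}L$. It gives a rational curve $C_t\subset Z$ with
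\[(H+t^{-1}L)\cdot C_t\le 2v\,\frac{(H+t^{-1}L)\cdot\Gamma_t}{-K_{Z^\nu}\cdot\Gamma_t}\le\frac{2v(1+2v)}{a}.\]
The curves $C_t$ have bounded degree, so they lie in finitely many numerical classes. Since $L\cdot C_t\to0$, we have $L\cdot C_t=0$ for small $t$.
\end{proof}

\subsection{Dimension of Families}
We use the following standard rigidity property twice.

\begin{lemma}\label{chain}
Let $L$ be a nef real class, $T$ a proper $k$-scheme and $\sC\subset X\times T$ a closed subset. Suppose that the fibers of $\sC$ over $T(k)$ are connected, are $L$-trivial, and contain a common point $x$. Then the image of $\sC$ in $X$ is $L$-trivial.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a curve in the image. There are a smooth projective curve $T'\to T$ and a section $\sigma$ of $\sC_{T'}\to T'$ which maps onto $\Gamma$. In the geometric generic fiber, $\sigma$ is joined to $x$ by a chain of irreducible curves. After a finite base change, each link of the chain gives a smooth projective surface, fibered over $T'$ and mapping to $X$. The junction points give sections of these surfaces.

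On each surface, $L$ is nef and has degree zero on a fiber. By the Hodge index theorem it is numerically a multiple of the fiber, so it has the same degree on all sections. Its degree on the constant section $x$ is zero. Hence so is its degree on $\sigma$.
\end{proof}

\begin{proposition}\label{dimension}
Let $L$ be a nef real class with $q(L)>0$. Let $f:\IP^1\to X$ be the normalization of a curve of minimal $H$-degree among the rational curves $C$ with $L\cdot C=0$. Then
\[\dim_{[f]}\Hom(\IP^1,X)\le2n+1.\]
\end{proposition}
\begin{proof}
Let $\sH$ be an irreducible component through $[f]$. Let $Z$ be the closure of the locus that it sweeps out, and put $w=\dim Z$. The points $g(0)$ with $g\in\sH$ fill a dense open subset $Z^\circ$ of $Z$, and possibly more.

Fix $x\in Z^\circ$ and an irreducible component $\sH_x$ of $\{g\in\sH:g(0)=x\}$. Let $F_x$ be the closure of the image of $\sH_x$ under $g\mapsto g(\infty)$. It contains $x$, because $\sH_x$ is stable under the automorphisms of $\IP^1$ fixing $0$.

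The fibers of $\sH_x\to F_x$ over points $y\ne x$ have dimension at most one. Otherwise bend-and-break \cite[\S II.5]{Kollar} would degenerate our curves to a reducible or nonreduced cycle with rational components. Since $L$ is nef, these components would be $L$-trivial, which contradicts minimality. Therefore
\begin{equation}\label{IW}
\dim\sH\le w+\dim F_x+1 .
\end{equation}
Moreover $F_x$ is $L$-trivial. To see this, apply \ref{chain} to the closure of the family $\sH_x$ in the Chow variety.

Let $j$ be as in \ref{degree}. We claim that $\dim F_x\le w-j$ for some $x\in Z^\circ$. This is clear if $j=0$. Otherwise, cut $Z$ by $w-j$ general members of a very ample multiple of $H$. Some component $Z'$ of the intersection has $L^j\cdot Z'>0$ and meets $Z^\circ$. On $Z'$, the class $L$ is the sum of an ample class and an effective one. Hence a general point $x\in Z'$ lies on no $L$-trivial curve in $Z'$. It also lies on no other component of the intersection. If $\dim F_x>w-j$, then cutting $F_x$ by the same divisors would give an $L$-trivial curve in $Z'$ through $x$. This proves the claim.

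By \eqref{IW} and \ref{degree}, we get $\dim\sH\le2w-j+1\le2n+1$.
\end{proof}

\subsection{Lifting}

\begin{proposition}\label{liftC}
In the situation of \ref{dimension}, the map $f$ extends to a map $f_Y:\IP^1\to Y$ for some lift $Y$ of $(X,H)$. The class of $f_Y$ is $q_Y$-dual to a multiple of an MBM class.
\end{proposition}
\begin{proof}
We have $\chi(f^*T_X)=2n$. By \cite[Thm~II.1.7]{Kollar} and \ref{family}, the scheme $\Hom_S(\IP^1_S,\sX)$ has an irreducible component $\sH$ through $[f]$ of local dimension at least $m+2n$. By \ref{dimension}, the closure of its image in $S$ has local dimension at least $m-1$ at $s$.

Suppose that $\sH$ lies in characteristic $p$, and let $T$ be a smooth alteration of it. Pullback to $\IP^1_T$ and cup product with $H^{2n-1}$ are two morphisms as in \ref{crystal}. They are therefore proportional. At a point above $[f]$, this says that $C=f(\IP^1)$ is numerically a positive multiple of $H^{2n-1}$. That is absurd, since $L\cdot C=0$ and $L\cdot H^{2n-1}>0$.

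So $\sH$ is flat over $W$, and it has a point over a finite extension of $W$ which specializes to $[f]$. This gives $Y$ and $f_Y$. By semicontinuity, $\dim_{[f_Y]}\Hom(\IP^1,Y)\le2n+1$.

By the Lefschetz $(1,1)$ theorem, the class of $f_Y$ is dual to a multiple of a primitive class $\delta\in\NS(Y)$. The specialization of $\delta$ is nonzero and orthogonal to $L$, so $q_Y(\delta)<0$.

Now repeat the dimension count over the Kuranishi space of $Y$, which is smooth of dimension $m$. The germ of the relative space of maps at $[f_Y]$ has dimension at least $m+2n$. Its central fiber has dimension at most $2n+1$. It maps into the smooth hypersurface on which $\delta$ stays of type $(1,1)$, so it maps onto the germ of that hypersurface. Thus a very general deformation of $(Y,\delta)$ contains a rational curve, and $\delta$ is MBM.
\end{proof}

\section{Proofs of Theorems}

\subsection{The Ample Cone}

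\subsubsection{Proof of Theorem~\ref{ample}.}
Part (b) follows from \ref{exist} and \ref{liftC}. The form $q$ is negative and bounded on $\Delta_H$ by \ref{BB}(a), \ref{lifts} and Theorem~\ref{AV}. In particular, the hyperplanes $\delta^\perp$ are locally finite in $\Pos(X)$.

We check that none of them meets $\Amp(X)$. Let $\delta$ be an MBM class on a lift $Y$. After a change of sign, $q_Y(\delta,-)$ is positive on $\Amp(Y)$, so it lies in the closed cone of curves of $Y$. Homological and numerical equivalence agree for $1$-cycles on $Y$, and effective cycles specialize to effective cycles. Hence $q(\delta,-)$ is a nonzero element of the closed cone of curves of $X$. By Kleiman's criterion it is positive on $\Amp(X)$.

So $\Amp(X)$ lies in the chamber containing $H$. Suppose that some class in this chamber is not ample. The segment joining it to $H$ stays in the chamber, and contains a nef class $L$ which is not ample. By (b), $L$ lies on one of the hyperplanes. This is a contradiction. \qed

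\subsection{The Cone Conjecture}
The following reduction is an adaptation of the argument of Markman and Yoshioka \cite{MY}.

\begin{proposition}\label{criterion}
Suppose that, for each $d$, the group $\Aut(X)$ has finitely many orbits on the polarizations of degree $d$. Then its action on $\Nef^+(X)$ has a rational polyhedral fundamental domain.
\end{proposition}
\begin{proof}
Let $G$ be the group of isometries of $(\NS(X),q)$ that preserve $\Pos(X)$. Let $\Pos^+$ be the convex hull of the rational points in the closure of $\Pos(X)$. The action of $G$ on $\Pos^+$ has a rational polyhedral fundamental domain $\Pi$. Any rational polyhedral cone in $\Pos^+$ meets the interiors of only finitely many translates of $\Pi$. For both facts see \cite[\S\S3--4]{Looijenga}.

Choose $B$ with $q\ge-B$ on $\Delta_H$, and let
\[\Sigma=\{\delta\in\NS(X):-B\le q(\delta)<0\}.\]
This set is $G$-invariant. Only finitely many hyperplanes $\delta^\perp$ with $\delta\in\Sigma$ meet $\Pi\cap\Pos(X)$ \cite{MY}. They cut $\Pi$ into rational polyhedral cones $\Pi_1,\dots,\Pi_r$ with nonempty interior. Call the translates $g\Pi_i$ \emph{tiles}.

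By Theorem~\ref{ample}, the interior of a tile is either contained in $\Amp(X)$ or disjoint from it. Call the tile \emph{ample} in the first case. Each point of $\Nef^+(X)$ lies in a rational polyhedral subcone with nonempty interior. The finitely many tiles whose interiors meet this subcone are ample, and they cover it. So $\Nef^+(X)$ is the union of the ample tiles.

Choose an integral class $h_i$ in the interior of $\Pi_i$. An ample tile $g\Pi_i$ is determined by the polarization $gh_i$, whose degree depends only on $i$. By hypothesis there are finitely many $\Aut(X)$-orbits of ample tiles. The convex hull of a set of representatives is a rational polyhedral cone whose translates cover $\Nef^+(X)$. A fundamental domain then exists by \cite[Prop.~4.1 and Application~4.14]{Looijenga}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{cone}.}
We verify the hypothesis of \ref{criterion}. Since $K_X=0$, the variety $X$ is not ruled. So, by \cite[Thm~2]{MM}, two polarizations on $X$ lie in the same $\Aut(X)$-orbit as soon as they have isomorphic polarized lifts.

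Suppose first that $X$ is not supersingular. Then $\NS(X)\otimes k\to\H^1(\Omega^1_X)$ is injective, by \cite[Prop.~A.1]{Yang}, which extends a result of van der Geer and Katsura. By Definition~\ref{def}(b), the equations in $\Def(X)$ for a basis of $\Pic(X)$ have independent linear terms modulo $p$. As in \cite{LM}, there is therefore a lift $Y$ over $W$ with $\Pic(Y)=\Pic(X)$.

Every polarization of $X$ is a polarization of $Y$. The Hodge monodromy operators of $Y$ induce a subgroup of finite index in $\mathrm O(\NS(Y))$. This subgroup has finitely many orbits on the classes of a given positive square. An element of it that takes one polarization to another is induced by an automorphism, by Verbitsky's Torelli theorem (see \cite[Thm~1.3 and \S6]{Markman}). This gives the required finiteness.

Now let $X$ be supersingular of $\HKn$-type. It suffices to consider primitive polarizations. We normalize $q$ as in \cite[\S2.1]{Yang}. By \cite[Prop.~4.1.1]{Yang},
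\[\NS(X)\otimes W\subset\H^2_\cris(X/W)\subset\NS(X)^\vee\otimes W .\]
Let $G_0$ be the group of isometries which act trivially on $\NS(X)^\vee/\NS(X)$. Its elements extend to automorphisms of the F-crystal $\H^2_\cris(X/W)$. It has finite index in $\mathrm O(\NS(X))$. So it suffices to fix a primitive polarization $\xi$ and to treat the ample classes $g\xi$ with $g\in G_0$.

We use the following output of the Kuga--Satake construction. It is established in \cite[\S4.3]{Yang}, in the part of the proof of the crystalline Torelli theorem that precedes any assumption on parallel transport.
\begin{quote}
Let $Y$ be a lift of $(X,\xi)$ which also carries a line bundle $\zeta$ with $p\nmid q(\zeta)$; such a lift exists. Let $g$ be an isometry of $\NS(X)$ which extends to $\H^2_\cris(X/W)$, and assume that $g\xi$ is ample. Then there are a lift $Y_g$ of $(X,g\xi)$ and a Hodge isometry $\H^2(Y,\IZ)\to\H^2(Y_g,\IZ)$ which sends $\xi$ to $g\xi$.
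\end{quote}
Here $Y$ does not depend on $g$, and all the $Y_g$ are of $\HKn$-type by \cite[Thm~2]{Yang}. The moduli space of marked manifolds of $\HKn$-type has finitely many components \cite{Markman}. By Verbitsky's theorem, the polarized varieties $(Y_g,g\xi)$ therefore fall into finitely many isomorphism classes. Hence the ample classes $g\xi$ lie in finitely many $\Aut(X)$-orbits. \qed

\subsection{Isotropic Line Bundles}

\subsubsection{Proof of Theorem~\ref{SYZ}.}
By \ref{liftL}, there is a lift $\sX_V$ of $(X,H)$ which carries $L$. We enlarge $V$ freely. On the complex fiber $Y$, the line bundle $L$ is nef and isotropic, hence semiample. Let $\pi:Y\to B$ be the associated fibration. By Matsushita's theorems \cite{Mat1,Mat2}, the variety $B$ is $\IQ$-factorial of dimension $n$ and Picard number one. Moreover, all fibers of $\pi$ are connected of pure dimension $n$.

Stratify $B$ so that $\pi$ is flat over each stratum. Take the closures of the strata in the Hilbert scheme of $\sX_V/V$. Let $T$ be the union of their special fibers, and let $\sC\subset X\times T$ be the universal family. Each $\sC_t$ is a flat limit of fibers of $\pi$. So it is connected, of pure dimension $n$, and satisfies $LH^{n-1}\cdot\sC_t=0$.

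We claim that $\sC_t$ is $L$-trivial. As $L$ is nef, $LH^{n-1}$ vanishes on each of its components. Any curve in a component is part of a one-dimensional complete intersection there, cut out by multiples of $H$. This proves the claim.

Fix $x\in X(k)$, and let $F$ be the union of the $\sC_t$ that contain $x$. By \ref{chain}, $F$ is $L$-trivial. By \ref{degree}, $\dim F\le n$. Hence we can choose $n+1$ members of a large multiple of $H$ whose intersection has dimension $n-1$ and misses $F$. Lift these divisors to $\sX_V$, and let $\Lambda$ be the intersection of the lifts.

Since $L^{n-1}H^{n+1}>0$, the set $\pi(\Lambda_\IC)$ contains a prime divisor $E\subset B$. By the properties of $B$, a multiple of $\pi^*E$ is a member of $|cL|$ on $Y$, for some $c>0$. Let $\mathcal D$ be its closure in the regular scheme $\sX_V$. It restricts to a member of $|cL|$ on $X$.

Suppose that $x\in\mathcal D$. Then $x$ is the specialization of a point $y\in\pi^{-1}(E)$, and the fiber of $\pi$ through $y$ meets $\Lambda$. The limit of this fiber is some $\sC_t$ which contains $x$ and meets $\Lambda$. This contradicts $\Lambda\cap F=\emptyset$. So $x$ is not in the stable base locus of $L$. As $x$ was arbitrary, $L$ is semiample.

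Finally, $L^{n+1}\equiv0$, so the base of the associated fibration has dimension at most $n$. Its fibers are $L$-trivial, so they have dimension at most $n$ by \ref{degree}. Hence they all have dimension $n$. \qed

\section{Examples and Applications}

In this section $X$ is of $\HKn$-type with $n\ge2$ and $p>n+1$. We normalize $q$ to be the integral Beauville--Bogomolov form of \cite[\S2.1]{Yang}. For a primitive polarization $H$, all lifts of $(X,H)$ are of $\HKn$-type \cite[Thm~2]{Yang}. So there is a constant $B=B(n)$ with $-B\le q<0$ on $\Delta_H$.

\subsection{Fourfolds}
For $n=2$ the walls can be listed. The following applies, for instance, to the Fano variety of lines on a smooth cubic fourfold when $p\ge7$ \cite[\S5.2]{Yang}.

\begin{corollary}
Let $n=2$ and $p\ge5$. Then $\Amp(X)$ is a connected component of the complement in $\Pos(X)$ of the hyperplanes $\delta^\perp$, where $\delta\in\NS(X)$ satisfies one of the following conditions:
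\begin{enumerate}[label=\upshape(\alph*)]
\item $q(\delta)=-2$;
\item $q(\delta)=-10$, and $\delta$ pairs evenly with $\H^2_{\mathrm{\acute et}}(X,\IZ_2(1))$.
\end{enumerate}
\end{corollary}
\begin{proof}
Over $\IC$ these conditions characterize the primitive MBM classes \cite{BHT,Mongardi}. They are unchanged by specialization. Conversely, a class on $X$ that satisfies one of them extends to a lift of $(X,H)$ by \ref{liftL}. So these classes form exactly the set $\Delta_H$, and Theorem~\ref{ample} applies.
\end{proof}

\subsection{Birational Boundedness}

\subsubsection{Proof of Theorem~\ref{charles}.}
Below, ``bounded'' means bounded in terms of $n$, $d$ and $p$. By \cite[Thm~4.2.2]{Yang}, a polarization of bounded degree has a bounded multiple which is very ample. So we may assume that $L$ is not ample. Note that $q(L)$ is a positive integer determined by $d$.

We first construct a polarization of bounded degree. Fix a primitive polarization $H$, and let $\Delta^+$ be the set of $\delta\in\Delta_H$ with $q(\delta,H)>0$. The elements of $\Delta^+$ orthogonal to $L$ generate a negative definite lattice $\Lambda_L$. Its rank is at most $22$, and these generators have square at least $-B$. So there are finitely many possibilities for $\Lambda_L$ together with its generators.

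The projection of $H$ to $\Lambda_L\otimes\IR$ pairs positively with all the generators. Hence so does some nonzero $x\in\Lambda_L$ with $|q(x)|\le B'$, where $B'$ depends only on $n$. For any other $\delta\in\Delta^+$ we have $u=q(\delta,L)\ge1$. The Cauchy--Schwarz inequality on $L^\perp$ gives
\[q(x,\delta)^2\le B'\Big(\frac{u^2}{q(L)}+B\Big)\le B'(1+B)\,u^2 .\]
Fix an integer $a$ with $a^2>B'(1+B)$. Then $A=aL+x$ lies in $\Pos(X)$ and pairs positively with $\Delta^+$. By Theorem~\ref{ample}, $A$ is ample. It has bounded degree, so $r_0A$ is very ample for an integer $r_0$ that depends only on $n,d,p$.

For a suitable $r$, again depending only on $n,d,p$, the class
\[M=rL-r_0A=(r-r_0a)L-r_0x\]
lies in $\Pos(X)$. It is not proportional to $A$. Let $A_0$ be the primitive class on the ray of $A$. By \ref{liftL}, $M$ extends to a lift $Y$ of $(X,A_0)$. On a very general deformation of $(Y,M)$, the class $M$ is ample, by Huybrechts' projectivity criterion \cite{Huy}. On that deformation it has $\binom{q(M)/2+n+1}{n}>0$ independent sections, by Kodaira vanishing and Riemann--Roch. By semicontinuity, $M$ is effective on $Y$, and hence on $X$.

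Thus $rL$ is the sum of a very ample divisor and an effective one, and $|rL|$ defines a birational map. Since $L$ is nef, the image has degree at most $D=r^{2n}d$. The image is nondegenerate, so the ambient projective space has dimension at most $N=D+2n-1$. \qed

\begin{thebibliography}{99}
\bibitem{AV1} E.~Amerik and M.~Verbitsky, Rational curves on hyperk\"ahler manifolds, \emph{IMRN} (2015).
\bibitem{AV2} E.~Amerik and M.~Verbitsky, Morrison--Kawamata cone conjecture for hyperk\"ahler manifolds, \emph{Ann. Sci. \'ENS} 50 (2017).
\bibitem{AV3} E.~Amerik and M.~Verbitsky, Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperk\"ahler geometry, \emph{IMRN} (2020).
\bibitem{BHT} A.~Bayer, B.~Hassett and Y.~Tschinkel, Mori cones of holomorphic symplectic varieties of K3 type, \emph{Ann. Sci. \'ENS} 48 (2015).
\bibitem{BM} A.~Bayer and E.~Macr\`i, MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations, \emph{Invent. Math.} 198 (2014).
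\bibitem{BO} P.~Berthelot and A.~Ogus, \emph{Notes on Crystalline Cohomology}, Princeton, 1978.
\bibitem{Birkar} C.~Birkar, The augmented base locus of real divisors over arbitrary fields, \emph{Math. Ann.} 368 (2017).
\bibitem{Bog} F.~Bogomolov, On the cohomology ring of a simple hyperk\"ahler manifold (on the results of Verbitsky), \emph{GAFA} 6 (1996).
\bibitem{BT} L.~Brantner and L.~Taelman, Deformations and lifts of Calabi--Yau varieties in characteristic $p$, preprint, 2024.
\bibitem{BK} M.~Brion and S.~Kumar, \emph{Frobenius Splitting Methods in Geometry and Representation Theory}, Birkh\"auser, 2005.
\bibitem{CTX} P.~Cascini, H.~Tanaka and C.~Xu, On base point freeness in positive characteristic, \emph{Ann. Sci. \'ENS} 48 (2015).
\bibitem{dCM} M.~de Cataldo and L.~Migliorini, The hard Lefschetz theorem and the topology of semismall maps, \emph{Ann. Sci. \'ENS} 35 (2002).
\bibitem{Charles} F.~Charles, Birational boundedness for holomorphic symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate conjecture, \emph{Ann. of Math.} 184 (2016).
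\bibitem{Deligne} P.~Deligne, Rel\`evement des surfaces K3 en caract\'eristique nulle, in \emph{Surfaces alg\'ebriques}, LNM 868, 1981.
\bibitem{EM} P.~Engel and M.~Mauri, Hyperk\"ahler SYZ conjecture, arXiv:2610.12277.
\bibitem{FHL} L.~Fu, X.~Huang and Z.~Li, Supersingular Tate conjecture for irreducible symplectic varieties of known types: I, arXiv:2609.38801.
\bibitem{Huy} D.~Huybrechts, Compact hyperk\"ahler manifolds: basic results, \emph{Invent. Math.} 135 (1999); erratum, 152 (2003).
\bibitem{Kollar} J.~Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.
\bibitem{LM} M.~Lieblich and D.~Maulik, A note on the cone conjecture for K3 surfaces in positive characteristic, \emph{Math. Res. Lett.} 25 (2018).
\bibitem{Looijenga} E.~Looijenga, Discrete automorphism groups of convex cones of finite type, \emph{Compos. Math.} 150 (2014).
\bibitem{Markman} E.~Markman, A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in \emph{Complex and Differential Geometry}, Springer, 2011.
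\bibitem{MarkmanLag} E.~Markman, Lagrangian fibrations of holomorphic-symplectic varieties of $\HKn$-type, in \emph{Algebraic and Complex Geometry}, Springer, 2014.
\bibitem{MY} E.~Markman and K.~Yoshioka, A proof of the Kawamata--Morrison cone conjecture for holomorphic symplectic varieties of $\HKn$ or generalized Kummer deformation type, \emph{IMRN} (2015).
\bibitem{MM} T.~Matsusaka and D.~Mumford, Two fundamental theorems on deformations of polarized varieties, \emph{Amer. J. Math.} 86 (1964).
\bibitem{Mat1} D.~Matsushita, On fibre space structures of a projective irreducible symplectic manifold, \emph{Topology} 38 (1999).
\bibitem{Mat2} D.~Matsushita, Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds, \emph{Math. Res. Lett.} 7 (2000).
\bibitem{MatIso} D.~Matsushita, On isotropic divisors on irreducible symplectic manifolds, \emph{Adv. Stud. Pure Math.} 74 (2017).
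\bibitem{Mongardi} G.~Mongardi, A note on the K\"ahler and Mori cones of hyperk\"ahler manifolds, \emph{Asian J. Math.} 19 (2015).
\bibitem{Ogus} A.~Ogus, Supersingular K3 crystals, \emph{Ast\'erisque} 64 (1979).
\bibitem{Ran} Z.~Ran, Hodge theory and deformations of maps, \emph{Compos. Math.} 97 (1995).
\bibitem{Yang} Z.~Yang, On irreducible symplectic varieties of $\HKn$-type in positive characteristic, arXiv preprint, first version November 2019.
\bibitem{Zou} H.~Zou, Rational multisections and unirationality of supersingular K3 surfaces, arXiv:2611.26115.
\end{thebibliography}

\end{document}
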